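\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Sp{\mathbb{S}}
\def\PP{\mathbb{P}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title[Periodic trajectories in almost every convex billiard]{Exponential bounds for periodic trajectories in almost every convex billiard}
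\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $3\le r<\infty$. We prove that in a prevalent convex body with positively curved boundary of class $\cC^r$, in any dimension, the number of periodic billiard trajectories with $n$ reflections grows at most exponentially in $n$. This answers Arnold's question on the growth of the number of periodic points for convex billiards of finite smoothness, with ``almost always'' understood as prevalence. All these trajectories are nondegenerate, with an exponential lower bound for the moduli of the eigenvalues of the Hessian of the action. In the class $\cC^\infty$ we obtain the weaker bound $\exp(n\,\omega(n))$, for any prescribed sequence $\omega(n)\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

The question of how fast the number of periodic points of a typical dynamical system can grow goes back to Artin and Mazur \cite{AM}, who found a dense set of smooth maps whose isolated periodic points grow at most exponentially. Arnold asked whether exponential growth is the most that occurs \emph{almost always}; see \cite[Problems 1992-13 and 1994-47]{Ar}. If typicality is based on Baire category, the answer is negative, both for single maps \cite{Ka} and for finite-parameter families \cite{Be21,Be26}. For the measure-theoretic notion of \emph{prevalence} \cite{HSY}, Kaloshin and Hunt \cite{KH} obtained the stretched exponential bound $\exp(Cn^{1+\delta})$ for diffeomorphisms. Quantitative results for dense sets of systems were proved by Yomdin \cite{Yo}, and Liao, Liu, and Wei \cite{LLW} recently showed that vector fields with at most exponential growth are dense.

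We study Arnold's question for the billiard in a convex body $\Omega\subseteq\R^{d+1}$, $d\ge1$, whose boundary has positive curvature. Let $P_n(\Omega)$ be the number of periodic trajectories with $n$ reflections. For a Baire generic table these trajectories are nondegenerate and each $P_n(\Omega)$ is finite; see Petkov and Stojanov \cite{PS87,PS88} and, for ovals, \cite{DOP}. These theorems give no rate. On the other hand, planar tables with a periodic trajectory that is degenerate to any given finite order are $\cC^\infty$ dense \cite{Ca}, and there is a $\cC^2$ open and dense set of smooth tables on which $P_n(\Omega)$ has positive exponential growth rate \cite{BDLGT}. We know of no earlier upper bound on the growth of $P_n(\Omega)$ for a prevalent set of tables.

Our main result is that, for every integer $r\ge3$, a prevalent table of class $\cC^r$ satisfies
\[
    P_n(\Omega)\le e^{Cn},\quad n\ge2,
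\]
for a constant $C=C(\Omega)$, and that the eigenvalues of the Hessian of the action at these trajectories are at least $e^{-Cn}$ in modulus (Theorem \ref{t:main}). In view of \cite{BDLGT}, the bound for $P_n(\Omega)$ is optimal up to the value of $C$. In the class $\cC^\infty$ we do not reach an exponential bound, but we miss it only by a factor in the exponent that may tend to infinity as slowly as we please (Theorem \ref{t:smooth}).

The perturbation schemes of \cite{KH} and \cite{LLW} treat an orbit by modifying the system at a point that is well separated, in phase space, from the rest of the orbit. A deformation of a billiard table is not local in phase space: it acts on every trajectory that hits the deformed part of the boundary, whatever its direction. The qualitative theory copes with this by showing that, generically, reflection points are repeated only for trivial reasons \cite{St}. A quantitative version would have to control all near coincidences among $n$ reflection points.

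Our proof needs no separation of reflection points, and it does not distinguish primitive trajectories from iterated or reversible ones. We use the generating function of Bialy and Mironov \cite{BM,Bi}, which is linear in the support function of the table. For any trajectory there is a deformation that increases the radii of curvature at \emph{all} reflection points and hardly moves those points. Its Hessian is positive on the eigenvectors with small eigenvalue, so repeated reflections reinforce one another and cannot cancel. The use of a monotone perturbation is borrowed from Wegner's estimate for random Schr\"odinger operators \cite{We}. The additional difficulty here is that the critical point moves with the parameter, and this motion may undo the shift of the eigenvalue. We rule this out at a scale where two ranks have stabilized: the number of small eigenvalues, and the number of directions in which deformations change the gradient. The framework of a random series with uniformly distributed coefficients, a discretization of the initial conditions, and the Borel--Cantelli lemma is that of \cite{KH}.

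Section \ref{sec:action} introduces the action and proves the deterministic estimates, which are uniform up to grazing. In Section \ref{sec:number} we state the theorems and reduce them to an estimate for the probability of a small eigenvalue. Section \ref{sec:families} contains a general proposition on degenerate critical points in linear families, from which that estimate is derived in Section \ref{sec:probability}.

\section{Support functions, periodic trajectories, and the action}\label{sec:action}

\subsection{Tables and prevalence}

Fix $d\ge1$ and let $\Sp\subseteq\R^{d+1}$ be the unit sphere. Functions on $\Sp$ are always extended to $\R^{d+1}$ as positively homogeneous functions of degree one, and derivatives refer to this extension. We put $\|h\|_j:=\max_{i\le j}\sup_{\Sp}|D^ih|$, using operator norms.

\begin{definition}[Tables]
For $r\in\{3,4,\ldots,\infty\}$ let $\cU^r$ be the open set of all $u\in\cC^r(\Sp)$ such that $u(\nu)>0$ and $D^2u(\nu)$ is positive definite on $\nu^\perp$, for all $\nu\in\Sp$. For $R\ge1$ let $\cU_R$ be the set of all $u\in\cC^3(\Sp)$ with
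\[
    \|u\|_3\le R,\qquad u(\nu)\ge R^{-1},\qquad D^2u(\nu)\ge R^{-1}\ \text{ on }\nu^\perp,\qquad \nu\in\Sp.
\]
\end{definition}

The elements of $\cU^r$ are the support functions of the convex bodies $\Omega$ that contain the origin in their interior and have a $\cC^r$ boundary of positive curvature. The boundary point with outer unit normal $\nu$ is $\nabla u(\nu)$; see \cite[Section 2.5]{Sc}. We identify $\Omega$ with $u$. Each $u\in\cU^r$ lies in some $\cU_R$.

\begin{definition}[Prevalence, \cite{HSY}]
A Borel set $\cB\subseteq\cC^r(\Sp)$ is \emph{shy} if there is a random element $g$ of $\cC^r(\Sp)$, with compactly supported law, such that $\PP(u+g\in\cB)=0$ for every $u\in\cC^r(\Sp)$. A property holds for \emph{prevalent} $u\in\cU^r$ if it holds for all $u\in\cU^r$ outside a shy set.
\end{definition}

Unless stated otherwise, $C$ denotes positive constants that depend only on $d$ and $R$, and $a\asymp b$ means $C^{-1}b\le a\le Cb$. The orthogonal projection onto a subspace $E$ is written $\Pi_E$.

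\subsection{The action and its Hessian}

\begin{definition}[Periodic trajectories]
Let $n\ge2$. An \emph{$n$-periodic trajectory} of $u\in\cU^3$ is a sequence $(q_k)_{k\in\Z/n\Z}$ in $\partial\Omega$ with $\ell_k:=|q_{k+1}-q_k|>0$ such that, with $v_k:=(q_{k+1}-q_k)/\ell_k$, the vector $v_{k-1}-v_k$ is a positive multiple of the outer normal at $q_k$. Their number is denoted by $P_n(u)$. We do not require $n$ to be the least period.
\end{definition}

Let $X_n$ be the open set of all $x=(x_k)_{k\in\Z/n\Z}\in(\R^{d+1}\setminus\{0\})^n$ for which the unit vectors $v_k:=x_k/|x_k|$ satisfy $v_{k-1}\ne v_k$. On $X_n$ we set $w_k:=v_{k-1}-v_k$ and $\nu_k:=w_k/|w_k|$. Then
\begin{equation}\label{eq:refl}
    \<v_{k-1},\nu_k\>=-\<v_k,\nu_k\>=\tfrac12|w_k|,\qquad v_k=v_{k-1}-2\<v_{k-1},\nu_k\>\nu_k.
\end{equation}
For $h\in\cC^3(\Sp)$ define functions on $X_n$ by
\[
    S_h:=\sum_k h(w_k),\qquad W_h:=S_h+\frac12\sum_k(|x_k|-1)^2.
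\]
The restriction of $S_u$ to $\Sp^n$ is the action of \cite{BM,Bi}. The second term of $W_u$ only serves to let us work in a Euclidean space.

Let $v\in X_n\cap\Sp^n$, let $\xi=(\xi_k)$ with $\xi_k\perp v_k$ be a tangent vector, and write $\dot\nu_k:=d\nu_k(\xi)=\Pi_{\nu_k^\perp}(\xi_{k-1}-\xi_k)/|w_k|$. Since $(v_k+s\xi_k)/|v_k+s\xi_k|=v_k+s\xi_k-\frac12s^2|\xi_k|^2v_k+O(s^3)$, we have
\begin{align}
    \<\nabla S_h,\xi\>&=\sum_k\<\nabla h(\nu_{k+1})-\nabla h(\nu_k),\xi_k\>,\label{eq:grad}\\
    \<\nabla^2S_h\,\xi,\xi\>&=\sum_k|w_k|\<D^2h(\nu_k)\dot\nu_k,\dot\nu_k\>-\sum_k\<\nabla h(\nu_{k+1})-\nabla h(\nu_k),v_k\>|\xi_k|^2.\label{eq:hess}
\end{align}

The function $S_u$ is homogeneous of degree zero in each $x_k$, so all critical points of $W_u$ lie in $\Sp^n$. By \eqref{eq:grad}, $v$ is critical if and only if the points $q_k:=\nabla u(\nu_k)$ satisfy $q_{k+1}-q_k=\ell_kv_k$ with real $\ell_k$. In that case $\nu_k\ne\nu_{k+1}$ by \eqref{eq:refl}, so $\<q_{k+1}-q_k,\nu_{k+1}\>>0$ by strict convexity, and thus $\ell_k>0$. Hence \emph{the critical points of $W_u$ correspond bijectively to the $n$-periodic trajectories of $u$}, and we identify the two.

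At a critical point $v$, the Hessian $A:=\nabla^2W_u(v)$ is the identity on the radial directions, and on tangent vectors it is given by
\begin{equation}\label{eq:A}
    (A\xi)_k=\Pi_{v_k^\perp}(\eta_{k+1}-\eta_k)-\ell_k\xi_k,\qquad \eta_k:=D^2u(\nu_k)\dot\nu_k\in\nu_k^\perp.
\end{equation}

\begin{definition}[Nondegeneracy]
Let $\gamma_n(u)\in[0,1]$ be the largest $\gamma\le1$ such that all eigenvalues of $A$, at all $n$-periodic trajectories of $u$, have modulus at least $\gamma$.
\end{definition}

Repeating a trajectory and an eigenvector $k$ times, we see from \eqref{eq:A} that
\begin{equation}\label{eq:iterate}
    \gamma_{kn}(u)\le\gamma_n(u),\quad k\ge1.
\end{equation}

\subsection{Uniform estimates}

\begin{lemma}\label{l:chords}
Let $v$ be an $n$-periodic trajectory of $u\in\cU_R$. Then, for all $k$,
\begin{equation}\label{eq:chords}
    |w_k|\asymp|w_{k+1}|\asymp|\nu_{k+1}-\nu_k|\asymp\ell_k\ge e^{-Cn}.
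\end{equation}
The ball of radius $e^{-Cn}$ about $v$ lies in $X_n$. On it, the derivatives of order $1,2,3$ of $w_k$, $|w_k|$, and $\nu_k$ are bounded by $e^{Cn}$, and those of $S_h$ by $e^{Cn}\|h\|_3$.
\end{lemma}

\begin{proof}
Let $\nu,\nu'\in\Sp$, $q=\nabla u(\nu)$, and $q'=\nabla u(\nu')$. The homogeneous functions $u-R^{-1}|\cdot|$ and $R|\cdot|-u$ are convex, and such a function $f$ satisfies $f(\nu)\ge\<\nabla f(\nu'),\nu\>$. This gives
\[
    \tfrac1{2R}|\nu-\nu'|^2\le\<q-q',\nu\>\le\tfrac R2|\nu-\nu'|^2.
\]
Adding the left inequality to the one with $\nu$ and $\nu'$ exchanged, we get $|q-q'|\ge|\nu-\nu'|/R$. As $\nabla u$ is Lipschitz on $\Sp$, it follows that $|q-q'|\asymp|\nu-\nu'|$ and $\<q-q',\nu\>\asymp|q-q'|^2$. Applied to the two ends of a chord, together with \eqref{eq:refl}, this proves the comparisons in \eqref{eq:chords}.

Since $\sum_k\ell_kv_k=0$, some $v_k$ has $\<v_k,v_0\><0$. So $\max_k|w_k|\ge1/n$, and the lower bound follows because consecutive $|w_k|$ are comparable. The remaining assertions follow from the lower bound by the chain rule.
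\end{proof}

\begin{lemma}\label{l:stable}
Let $v$ and $v'$ be $n$-periodic trajectories of $u\in\cU_R$ and $u'\in\cU_R$, respectively. Then
\[
    |v-v'|\le e^{Cn}\big(|\nu_0-\nu_0'|+|v_0-v_0'|+\|u-u'\|_1\big).
\]
\end{lemma}

\begin{proof}
The function $\Phi:=u^2/2$ is $\cC^1$ on $\R^{d+1}$. Away from the origin, $D^2\Phi=\nabla u\otimes\nabla u+u\,D^2u$ satisfies $C^{-1}\le D^2\Phi\le C$. Therefore $\nabla\Phi$ is a bijection of $\R^{d+1}$, and its inverse $G$ satisfies
\[
    |G(x)-G(y)|\le C|x-y|,\qquad \<G(x)-G(y),x-y\>\ge C^{-1}|x-y|^2.
\]
The map $G$ is the gradient of the Legendre transform $\Phi^*$. At $q=\nabla u(\nu)$ we have $G(q)=\nu/u(\nu)$ and $\Phi^*(q)=1/2$. Marking the objects attached to $u'$ with a prime, we also have
\[
    |G(x)-G'(x)|\le C\,|\nabla\Phi'(G'(x))-\nabla\Phi(G'(x))|\le C|x|\,\|u-u'\|_1.
\]

For $e\in\Sp$ and $\ell>0$ put
\[
    \Gamma(q,e,\ell):=\int_0^1\<G(q+s\ell e),e\>\,ds=\frac{\Phi^*(q+\ell e)-\Phi^*(q)}{\ell}.
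\]
Then $\Gamma(q_k,v_k,\ell_k)=0=\Gamma'(q_k',v_k',\ell_k')$, and $|\Gamma(q,e,\ell)-\Gamma(q,e,\ell')|\ge C^{-1}|\ell-\ell'|$. With $\delta_k:=|q_k-q_k'|+|v_k-v_k'|+\|u-u'\|_1$ we obtain
\[
    |\ell_k-\ell_k'|\le C\,|\Gamma(q_k,v_k,\ell_k')-\Gamma'(q_k',v_k',\ell_k')|\le C\delta_k.
\]
Now $q_{k+1}=q_k+\ell_kv_k$, $\nu_{k+1}=G(q_{k+1})/|G(q_{k+1})|$, and \eqref{eq:refl} give $\delta_{k+1}\le C\delta_k$. Finally, $|q_0-q_0'|\le C|\nu_0-\nu_0'|+\|u-u'\|_1$.
\end{proof}

The next lemma says that there are few small eigenvalues, and that their eigenvectors move the reflection points.

\begin{lemma}\label{l:small}
There is $C_1=C_1(d,R)\ge1$ with the following property. Let $v$ be an $n$-periodic trajectory of $u\in\cU_R$, and let $E$ be spanned by the eigenvectors of $A$ whose eigenvalues have modulus at most $e^{-C_1n}$. Then $\dim E\le2d$ and
\begin{equation}\label{eq:Q}
    Q(\xi):=\sum_k|w_k|\,|\dot\nu_k|^2\ge e^{-C_1n}|\xi|^2,\quad\xi\in E.
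\end{equation}
\end{lemma}

\begin{proof}
The space $E$ consists of tangent vectors. For $\xi\in E$, \eqref{eq:hess} gives
\[
    R\,Q(\xi)\ge\<A\xi,\xi\>+\sum_k\ell_k|\xi_k|^2\ge(e^{-Cn}-e^{-C_1n})|\xi|^2,
\]
which implies \eqref{eq:Q} if $C_1$ is large.

Suppose that $\dim E>2d$. Then some nonzero $\xi\in E$ has $\xi_0=0$ and $\eta_0=0$. Put $f:=A\xi$. By \eqref{eq:A} there are real numbers $\tau_k$ with
\[
    \eta_{k+1}=\eta_k+\ell_k\xi_k+f_k+\tau_kv_k.
\]
Take the inner product with $\nu_{k+1}$. Since $\eta_k\perp\nu_k$ and $\eta_{k+1}\perp\nu_{k+1}$,
\[
    \tfrac12|w_{k+1}|\,|\tau_k|\le|\nu_{k+1}-\nu_k|\,|\eta_k|+\ell_k|\xi_k|+|f_k|.
\]
By \eqref{eq:chords}, $|\eta_{k+1}|\le C(|\eta_k|+|\xi_k|)+e^{Cn}|f_k|$. Differentiating the second identity in \eqref{eq:refl} yields $|\xi_{k+1}|\le|\xi_k|+4|\dot\nu_{k+1}|\le|\xi_k|+4R|\eta_{k+1}|$. Induction on $k$ now gives $|\xi|\le e^{Cn}|f|\le e^{(C-C_1)n}|\xi|$, which is impossible for large $C_1$.
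\end{proof}

\section{On the number of periodic trajectories}\label{sec:number}

\subsection{The main results}

\begin{theorem}\label{t:main}
Let $d\ge1$ and $r\ge3$ be integers. For prevalent $u\in\cU^r$ there is a constant $C(u)$ such that
\begin{equation}\label{eq:main}
    \gamma_n(u)\ge e^{-C(u)n}\quad\text{and}\quad P_n(u)\le e^{C(u)n},\qquad n\ge2.
\end{equation}
If such a $u$ lies in $\cU_R$, then $\limsup_{n\to\infty}\frac1n\log P_n(u)$ is bounded in terms of $d$, $r$, and $R$.
\end{theorem}

\begin{theorem}\label{t:smooth}
Let $d\ge1$ and let $\omega(n)$ be positive numbers tending to infinity. For prevalent $u\in\cU^\infty$, all $\gamma_n(u)$ are positive, all $P_n(u)$ are finite, and
\[
    \gamma_n(u)\ge e^{-n\,\omega(n)}\quad\text{and}\quad P_n(u)\le e^{n\,\omega(n)}\qquad\text{for all large }n.
\]
\end{theorem}

In both theorems the bound for $P_n$ is derived from a bound for $\gamma_n$, by the following standard argument.

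\begin{lemma}\label{l:count}
If $u\in\cU_R$ and $\gamma_n(u)>0$, then $P_n(u)\le e^{Cn}\gamma_n(u)^{-2d}$.
\end{lemma}

\begin{proof}
Let $v\ne v'$ be critical points of $W_u$. If $v'$ lies in the ball about $v$ given by Lemma \ref{l:chords}, Taylor's formula for $\nabla W_u$ yields $\gamma_n(u)|v-v'|\le e^{Cn}|v-v'|^2$. So in any case $|v-v'|\ge e^{-Cn}\gamma_n(u)$. By Lemma \ref{l:stable}, the initial data $(\nu_0,v_0)\in\Sp\times\Sp$ of distinct trajectories are at distance at least $e^{-Cn}\gamma_n(u)$. Comparing volumes finishes the proof.
\end{proof}

\subsection{Random deformations}

Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $m\ge1$ let $\sigma_m:=20^{-m}$, and let $\cN_m\subseteq\Sp$ be a maximal set with mutual distances greater than $\sigma_m/4$. Put
\[
    \psi_{m,a}(\nu):=\chi\big(|\nu-a|/\sigma_m\big)\,\big(1-\<\nu,a\>\big),\qquad a\in\cN_m,\ \nu\in\Sp.
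\]
We have $\#\cN_m\le C\sigma_m^{-d}$. For fixed $m$ the supports of the $\psi_{m,a}$ have bounded overlap, and $1-\<\nu,a\>=\frac12|\nu-a|^2$. Hence
\begin{equation}\label{eq:layer}
    \Big\|\sum_{a\in\cN_m}c_a\psi_{m,a}\Big\|_j\le C(d,j)\,\sigma_m^{2-j}\max_a|c_a|,\qquad j\ge0.
\end{equation}

\begin{definition}[The random function $g$]\label{d:g}
Let $0<\varepsilon\le1$, let $3\le r_1\le r_2\le\cdots$ be integers, and put $\varepsilon_m:=\varepsilon\sigma_m^{r_m}$. Define
\[
    g:=\sum_{m\ge1}\sum_{a\in\cN_m}c_{m,a}\,\psi_{m,a},
\]
where the $c_{m,a}$ are independent and $c_{m,a}$ has the uniform law on $[-\varepsilon_m,\varepsilon_m]$.
\end{definition}

By \eqref{eq:layer}, the series converges in $\cC^r(\Sp)$ if $r_m=r$ for all $m$, and in $\cC^\infty(\Sp)$ if $r_m\to\infty$. The convergence is uniform in the coefficients, so the law of $g$ has compact support in the respective space. From now on $J:=(2d+1)^2$.

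\begin{proposition}\label{p:prob}
There are constants $c_0=c_0(d)$ and $C_0=C_0(d,R)$ with the following property. Let $u\in\cC^3(\Sp)$, $\rho\ge3$, and $n\ge2$ with $e^{-n}\le\varepsilon$. Put $M:=C_0\,n\,(c_0\rho)^J$ and assume that $r_m\le\rho$ for all $m\le M$. Then
\[
    \PP\big(u+g\in\cU_R\ \text{ and }\ \gamma_n(u+g)\le e^{-M}\big)\le e^{-n}.
\]
\end{proposition}

We postpone the proof to Section \ref{sec:probability} and first deduce the theorems.

\subsection{Proof of Theorems \ref{t:main} and \ref{t:smooth}}

For Theorem \ref{t:main} take $r_m=r$ for all $m$. For Theorem \ref{t:smooth} let $r=\infty$, and let $r_m$ tend to infinity so slowly that
\[
    (r_{n^2})^J\le\min\{\omega(n),n\}^{1/2}\quad\text{for all large }n.
\]
In both cases put $M_{R,n}:=C_0(d,R)\,n\,(c_0r_{n^2})^J$. For fixed $R$ and large $n$ we have $M_{R,n}\le n^2$, so Proposition \ref{p:prob} applies with $\rho=r_{n^2}$.

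The set
\[
    \cB_{R,n}:=\{u\in\cU_R\cap\cC^r(\Sp):\gamma_n(u)\le e^{-M_{R,n}}\}
\]
is closed in $\cC^r(\Sp)$, because by \eqref{eq:chords} the $n$-periodic trajectories of all $u\in\cU_R$ lie in one compact subset of $X_n$. Thus
\[
    \cB:=\bigcup_{R=1}^\infty\ \limsup_{n\to\infty}\cB_{R,n}
\]
is a Borel set. By Proposition \ref{p:prob} and the Borel--Cantelli lemma, $\PP(u+g\in\cB)=0$ for every $u\in\cC^r(\Sp)$. So $\cB$ is shy.

Let $u\in\cU^r\setminus\cB$ and choose an integer $R$ with $u\in\cU_R$. For large $n$ we have $\gamma_n(u)>e^{-M_{R,n}}$ and, by Lemma \ref{l:count}, $P_n(u)\le\exp(Cn+2dM_{R,n})$. By \eqref{eq:iterate}, $\gamma_n(u)>0$ and hence $P_n(u)<\infty$ for every $n\ge2$. In the first case $M_{R,n}/n$ is a constant depending only on $d$, $r$, and $R$. In the second case $M_{R,n}=O(n\sqrt{\omega(n)})$. Both theorems follow. \qed

\medskip

Arnold phrased his question in terms of families. Our result gives the following statement of that kind.

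\begin{corollary}
Let $3\le r<\infty$ and let $(u_\alpha)$ be a continuous family in $\cU^r$, parameterized by a compact manifold. Let $g$ be as in Definition \ref{d:g}, with $r_m=r$ and $\varepsilon$ sufficiently small. Then, almost surely, $u_\alpha+g$ satisfies \eqref{eq:main} for Lebesgue almost every $\alpha$.
\end{corollary}

\begin{proof}
For small $\varepsilon$, all $u_\alpha+g$ lie in $\cU^r$. Apply Fubini's theorem to the set of all $(\alpha,g)$ with $u_\alpha+g\in\cB$.
\end{proof}

\begin{remark}
(1) Hyperbolic basic sets persist under $\cC^2$ small deformations of the table. By \cite{BDLGT} there is therefore a nonempty open subset of $\cU^r$ on which $\limsup\frac1n\log P_n(u)>0$. Open sets are not shy, so no subexponential bound is prevalent.

(2) Our constant in \eqref{eq:main} grows polynomially with $r$, which is the reason for the loss in Theorem \ref{t:smooth}. We do not know whether an exponential bound is prevalent in $\cU^\infty$.
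\end{remark}

\section{Degenerate critical points in linear families}\label{sec:families}

This section does not refer to billiards. We consider a family of functions with $l+1$ parameters. The parameters $t_1,\ldots,t_l$ change the gradient in $l$ of the almost degenerate directions. The parameter $t_0$ hardly changes the gradient but increases the Hessian. It is essential that nothing depends on the dimension $N$.

\begin{proposition}\label{p:thin}
There is an integer $\kappa=\kappa(d)\ge1$ with the following property. Let $1\le p\le2d$, $0\le l\le p$, $\Lambda\ge2$, and $0<\beta\le\theta:=\Lambda^{-\kappa}$. Let $U\subseteq\R^N$ be a closed ball and $I\subseteq[-1,1]^{l+1}$ a set, both of diameter at most $\theta$. Let $F,H_0,\ldots,H_l\in\cC^3(U)$ have derivatives of order $1,2,3$ bounded by $\Lambda$, and assume that $|\nabla H_0|\le\theta$ on $U$. Put $F_t:=F+\sum_{i=0}^lt_iH_i$.

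Let $Z\subseteq U\times I$ be a set such that, for each $(x,t)\in Z$, we have $\nabla F_t(x)=0$, and $A:=\nabla^2F_t(x)$ has a $p$-dimensional invariant subspace $E$ for which the following hold:
\begin{enumerate}
    \item[(a)] $|A\xi|\le\beta|\xi|$ on $E$, and $|A\xi|\ge\Lambda^{-1}|\xi|$ on $E^\perp$.
    \item[(b)] $\<\nabla^2H_0(x)\xi,\xi\>\ge\Lambda^{-1}|\xi|^2$ on $E$.
    \item[(c)] $|\sum_{i=1}^ls_i\,\Pi_E\nabla H_i(x)|\ge\Lambda^{-1}|s|$ for all $s\in\R^l$.
    \item[(d)] $|\Pi_K\nabla H_0(x)|\le\beta$, where $K$ is the orthogonal complement in $E$ of the space $L:=\spn\{\Pi_E\nabla H_i(x):1\le i\le l\}$.
\end{enumerate}
Then the projection of $Z$ to $\R^{l+1}$ has outer Lebesgue measure at most $\Lambda^\kappa\beta$.
\end{proposition}

\begin{proof}
Write $a\lesssim b$ if $a\le\Lambda^cb$ with $c$ depending only on $d$, and in particular not on $\kappa$. At a point of $Z$, every $\xi\in\R^N$ satisfies
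\begin{equation}\label{eq:dist}
    \dist(\xi,E)\lesssim|A\xi|,\qquad \dist(\xi,K)\lesssim|A\xi|+\sum_{i=1}^l|\<\nabla H_i(x),\xi\>|.
\end{equation}
The first inequality follows from (a). For the second, (c) gives $|\Pi_L\xi|\le\Lambda\sum_{i\ge1}|\<\Pi_E\nabla H_i,\xi\>|$, and $\<\Pi_E\nabla H_i,\xi\>=\<\nabla H_i,\xi\>-\<\nabla H_i,\Pi_{E^\perp}\xi\>$.

Take two points $(x,t)$ and $(x',t')$ of $Z$, and mark the objects attached to the second with a prime. Put
\[
    y:=x'-x,\quad s:=t'-t,\quad s^+:=(s_1,\ldots,s_l),\quad D:=|y|+|s|\le2\theta.
\]
We have $\|A'-A\|\lesssim D$ and $|\nabla H_i(x')-\nabla H_i(x)|\lesssim D$. Apply \eqref{eq:dist} at each of the two points to the unit vectors of the spaces $E$ and $K$ of the other point. This yields
\begin{equation}\label{eq:proj}
    \|\Pi_{E'}-\Pi_E\|+\|\Pi_{K'}-\Pi_K\|\lesssim D+\beta.
\end{equation}
The same bound follows for $\Pi_L=\Pi_E-\Pi_K$.

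\emph{Step 1: the critical point equation.} Subtracting $\nabla F_t(x)=0$ from $\nabla F_{t'}(x')=0$ and using Taylor's formula and $|\nabla H_0|\le\theta$, we find
\[
    \Big|Ay+\sum_{i=1}^ls_i\nabla H_i(x)\Big|\lesssim\theta D.
\]
Project onto $E$. Since $|\Pi_EAy|\le\beta|y|\le\theta D$, (c) gives $|s^+|\lesssim\theta D$. Then also $|Ay|\lesssim\theta D$. By \eqref{eq:dist},
\begin{equation}\label{eq:step1}
    |s^+|+|\Pi_{E^\perp}y|\lesssim\theta D.
\end{equation}

\emph{Step 2: the directions in $K$.} Suppose that $\Pi_Ky\ne0$, and put $e:=\Pi_Ky/|\Pi_Ky|$ and $e':=\Pi_{K'}e$. By (d) at both points and \eqref{eq:proj},
\[
    |\<\nabla H_0(x')-\nabla H_0(x),e\>|\le2\beta+\theta|e-e'|\lesssim\theta D+\beta.
\]
Taylor's formula gives $|\<\nabla^2H_0(x)y,e\>|\lesssim\theta D+\beta$. By (b),
\[
    \Lambda^{-1}|\Pi_Ky|\le\<\nabla^2H_0(x)\Pi_Ky,e\>\lesssim|y-\Pi_Ky|+\theta D+\beta.
\]
Since $y-\Pi_Ky=\Pi_Ly+\Pi_{E^\perp}y$, we conclude from \eqref{eq:step1} that
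\begin{equation}\label{eq:step2}
    |y|\lesssim|\Pi_Ly|+\theta D+\beta.
\end{equation}
If $\Pi_Ky=0$, this is immediate from \eqref{eq:step1}.

\emph{Step 3: the small eigenvalues.} Now let $e$ be any unit vector in $E$, and put $e':=\Pi_{E'}e$. By (a) and the symmetry of $A'$, we have $|\<(A'-A)e,e'\>|\le2\beta$. Moreover,
\[
    \|A'-A-s_0\nabla^2H_0(x)\|\lesssim|y|+|s^+|.
\]
By (b) and \eqref{eq:proj}, $\<\nabla^2H_0(x)e,e'\>\ge\Lambda^{-1}-\Lambda|e-e'|\ge(2\Lambda)^{-1}$ if $\kappa$ is large. Thus
\begin{equation}\label{eq:step3}
    |s_0|\lesssim|y|+|s^+|+\beta.
\end{equation}

\emph{Step 4: covering.} Together, \eqref{eq:step1}, \eqref{eq:step2}, and \eqref{eq:step3} give $D\lesssim|\Pi_Ly|+\theta D+\beta$. Let $L_*$ be the space $L$ at one fixed point of $Z$. Then $\|\Pi_L-\Pi_{L_*}\|\lesssim\theta$ by \eqref{eq:proj}, so we may replace $L$ by $L_*$. For large $\kappa$ the term $\theta D$ can be absorbed on the left. Hence any two points of $Z$ satisfy
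\[
    |t'-t|\lesssim|\Pi_{L_*}(x'-x)|+\beta.
\]
As $\dim L_*=l$, the set $\Pi_{L_*}(U)$ can be covered by $\lesssim\beta^{-l}$ sets of diameter at most $\beta$. So the projection of $Z$ to $\R^{l+1}$ can be covered by $\lesssim\beta^{-l}$ sets of diameter $\lesssim\beta$. Its outer measure is therefore $\lesssim\beta$, which proves the assertion for large $\kappa$.
\end{proof}

\section{On the probability of a small eigenvalue}\label{sec:probability}

\subsection{A deformation that acts at all reflection points}

\begin{definition}[Adapted sets]
A set $B\subseteq\cN_m$ is \emph{$m$-adapted} to $v\in X_n$ if $\#B\le n$, its points have mutual distances greater than $4\sigma_m$, and each $\nu_k$ is within $\sigma_m/2$ of a point $a_k\in B$.
\end{definition}

\begin{lemma}\label{l:adapted}
For every $v\in X_n$ and $m_0\ge1$ there is an $m$-adapted set for some $m$ with $m_0\le m<m_0+n$.
\end{lemma}

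\begin{proof}
Let $N_m$ be the largest cardinality of a subset of $\{\nu_k\}$ with mutual distances greater than $5\sigma_m$. These numbers are nondecreasing in $m$ and lie in $[1,n]$. So $N_m=N_{m+1}$ for some $m$ in the given range. Let $Y$ be a subset realizing $N_m$. As $5\sigma_{m+1}=\sigma_m/4$, every $\nu_k$ is within $\sigma_m/4$ of $Y$. Replace each point of $Y$ by a point of $\cN_m$ at distance at most $\sigma_m/4$.
\end{proof}

Let $B$ be $m$-adapted to $v$ and put $h_B:=\sum_{a\in B}\psi_{m,a}$. On the set of all $x\in X_n$ with $|\nu_k(x)-a_k|\le\sigma_m$ for all $k$, we have
\begin{equation}\label{eq:H0}
    S_{h_B}=\sum_k\big(|w_k|-\<w_k,a_k\>\big).
\end{equation}
There $\nabla h_B(\nu_k)=\nu_k-a_k$, and $D^2h_B(\nu_k)$ is the identity on $\nu_k^\perp$. At the points of this set that lie in $\Sp^n$, \eqref{eq:grad} and \eqref{eq:hess} therefore give, for tangent vectors $\xi$,
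\begin{equation}\label{eq:positive}
    |\nabla S_{h_B}|\le2\sqrt n\,\sigma_m,\qquad \<\nabla^2S_{h_B}\,\xi,\xi\>\ge Q(\xi)-2\sigma_m|\xi|^2.
\end{equation}

\subsection{Stabilization of the ranks}

Let $\kappa$ be the constant of Proposition \ref{p:thin}. The constant $c_0\ge8d\kappa+2$ will be fixed at the end. Put
\[
    b:=c_0\rho,\qquad \lambda_j:=\exp(C_0\,n\,b^j),\quad0\le j\le J,
\]
so that $\lambda_{j+1}=\lambda_j^b$ and $\lambda_J=e^M$. We take $C_0\ge C_1$ so large that $\lambda_0$ exceeds $20^n$ and each of the finitely many factors of the form $C$ or $e^{Cn}$ that occur below. These factors come from Section \ref{sec:action} and \eqref{eq:layer}, so $C_0$ depends only on $d$ and $R$. The letter $c$ denotes constants that depend only on $d$, and not on $c_0$.

Let $\cF_j$ be the set of all $\psi_{m,a}$ with $\sigma_m\ge\lambda_j^{-1}$. Then $\#\cF_j\le\lambda_j^{d+1}$.

Consider an $n$-periodic trajectory $v$ of a table in $\cU_R$. Let $E_j$ be spanned by the eigenvectors of $A$ whose eigenvalues have modulus at most $\lambda_j^{-1}$, and let $p_j:=\dim E_j$. Call a sequence $\psi_1,\ldots,\psi_l$ in $\cF_j$ \emph{$j$-independent} if the vectors $y_i:=\Pi_{E_j}\nabla S_{\psi_i}(v)$ satisfy
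\[
    \dist\big(y_i,\spn\{y_1,\ldots,y_{i-1}\}\big)\ge\lambda_j^{-1},\quad1\le i\le l.
\]
Let $l_j$ be the greatest length of such a sequence. By Lemma \ref{l:small}, $0\le l_j\le p_j\le2d$.

\begin{lemma}\label{l:ranks}
If $p_J\ge1$, there is $j<J$ with $p_j=p_{j+1}\ge1$ and $l_j=l_{j+1}$.
\end{lemma}

\begin{proof}
We have $E_{j+1}\subseteq E_j$. If equality holds, every $j$-independent sequence is $(j+1)$-independent, so $l_{j+1}\ge l_j$. Hence the $J+1$ pairs $(p_j,p_j-l_j)$ are lexicographically nonincreasing in the set $\{0,\ldots,2d\}^2$, which has $J$ elements. Two consecutive pairs must coincide.
\end{proof}

\subsection{Proof of Proposition \ref{p:prob}}

For an index $j<J$ we abbreviate
\[
    \lambda:=\lambda_j,\qquad\Lambda:=\lambda^{8d},\qquad\theta:=\Lambda^{-\kappa},\qquad\beta:=\lambda^{1-b}\le\theta.
\]

\emph{Step 1: types.} A \emph{type} consists of an index $j<J$, integers $1\le p\le2d$ and $0\le l\le p$, distinct functions $\psi_1,\ldots,\psi_l\in\cF_j$, and an integer $m$ for which $\sigma:=\sigma_m$ satisfies
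\begin{equation}\label{eq:sigma}
    \theta\lambda^{-2}\le\sigma\le\theta\lambda^{-1}.
\end{equation}
For each $j$ there are at most $\lambda^c$ types. Since $b\ge8d\kappa+2$, the functions $\psi_{m,a}$ belong to $\cF_{j+1}\setminus\cF_j$. In particular $m\le M$, so $r_m\le\rho$ and
\begin{equation}\label{eq:eps}
    \varepsilon_m\ge e^{-n}\sigma^\rho\ge\lambda^{-c\rho}.
\end{equation}

We say that a pair $(g,v)$ is \emph{of this type} if $u+g\in\cU_R$ and $v$ is an $n$-periodic trajectory of $u+g$ such that
\begin{itemize}
    \item $p_j=p_{j+1}=p$ and $l_j=l_{j+1}=l$,
    \item $\psi_1,\ldots,\psi_l$ is $j$-independent,
    \item there is a set that is $m$-adapted to $v$.
\end{itemize}
Suppose that $u+g\in\cU_R$ and $\gamma_n(u+g)\le e^{-M}$. The $n$-periodic trajectories form a compact set, so one of them has $p_J\ge1$. By Lemma \ref{l:ranks}, Lemma \ref{l:adapted}, and $20^n\le\lambda$, it gives a pair of some type.

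It thus suffices to fix a type and to bound the probability that a pair of this type exists. This event, and the similar ones below, are projections of Borel sets and hence measurable.

\emph{Step 2: localization.} Let $t^+=(t_1,\ldots,t_l)$ be the coefficients of $\psi_1,\ldots,\psi_l$ in $g$. We condition on all coefficients of $g$ other than $t^+$ and $(c_{m,a})_{a\in\cN_m}$. Partition $\Sp\times\Sp\times[-1,1]^l$ into at most $\lambda^c$ Borel cells of diameter at most $\sigma^3$. Fix a cell, and call $(g,v)$ \emph{bad} if it is of the given type and $(\nu_0,v_0,t^+)$ lies in this cell.

Assume that a bad pair $(g_*,v_*)$ exists. For any other bad pair $(g,v)$, \eqref{eq:layer} and $\varepsilon_m\le\sigma^3$ give $\|g-g_*\|_1\le C\sigma^3$. By Lemma \ref{l:stable},
\[
    |v-v_*|\le\lambda\sigma^3\le\sigma^2.
\]
Let $U$ be the closed ball of radius $\sigma^2$ about $v_*$, and let $B$ be $m$-adapted to $v_*$. By Lemma \ref{l:chords}, $U\subseteq X_n$ and $|\nu_k(x)-\nu_k(v_*)|\le\lambda\sigma^2\le\sigma/2$ on $U$. So \eqref{eq:H0} is valid on all of $U$.

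Choose $a_*\in B$ and make the volume preserving change of variables
\[
    t_0:=c_{m,a_*},\qquad c_a':=c_{m,a}-t_0\ \ (a\in B\setminus\{a_*\}),\qquad c_a':=c_{m,a}\ \ (a\in\cN_m\setminus B).
\]
Fix a value of $(c_a')$ that occurs for a bad pair. As a function of $t=(t_0,t^+)$, we then have
\[
    u+g=u_0+t_0h_B+\sum_{i=1}^lt_i\psi_i
\]
with a fixed function $u_0$. Evaluating at the bad pair and using \eqref{eq:layer}, we see that $\|u_0\|_3\le C$.

\emph{Step 3: the hypotheses of Proposition \ref{p:thin}.} Put
\[
    F:=W_{u_0},\qquad H_0:=S_{h_B},\qquad H_i:=S_{\psi_i}\quad(1\le i\le l),
\]
so that $F_t=W_{u+g}$. Let $Z$ be the set of all $(v,t)$ that come from bad pairs with the fixed value of $(c_a')$, and let $I$ be its projection to $\R^{l+1}$. The diameters of $U$ and $I$ are at most $2\sigma^2$ and $3\sigma^3$, hence at most $\theta$.

By Lemma \ref{l:chords} and \eqref{eq:H0}, the derivatives of order $1,2,3$ of $F$ and $H_0$ are bounded by $\lambda$ on $U$. Since $\|\psi_i\|_3\le C\lambda$, those of $H_1,\ldots,H_l$ are bounded by $\lambda^2$. By \eqref{eq:positive} and homogeneity, $|\nabla H_0|\le4\sqrt n\,\sigma\le\theta$ on $U$. At a point of $Z$ we take $E:=E_j=E_{j+1}$ and check the four conditions.

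(a) The eigenvalues of $A$ on $E$ have modulus at most $\lambda_{j+1}^{-1}\le\beta$, and those on $E^\perp$ have modulus greater than $\lambda^{-1}$.

(b) By \eqref{eq:Q} and \eqref{eq:positive}, $\nabla^2H_0\ge\lambda^{-1}-2\sigma\ge\Lambda^{-1}$ on $E$.

(c) Let $l\ge1$. The linear map $s\mapsto\sum_is_iy_i$ has norm at most $\lambda^3$. By $j$-independence, the product of its $l$ singular values is at least $\lambda^{-l}$. So the least of them is at least $\lambda^{-4l}\ge\Lambda^{-1}$.

(d) The sequence $\psi_1,\ldots,\psi_l$ is $(j+1)$-independent. As $l_{j+1}=l$, it cannot be extended by any $\psi_{m,a}\in\cF_{j+1}$. This means that
\[
    |\Pi_K\nabla S_{\psi_{m,a}}|=\dist(\Pi_E\nabla S_{\psi_{m,a}},L)<\lambda_{j+1}^{-1}.
\]
Summing over $a\in B$ gives $|\Pi_K\nabla H_0|\le n\lambda^{-b}\le\beta$.

Proposition \ref{p:thin} now shows that $I$ has measure at most $\Lambda^\kappa\beta$.

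\emph{Step 4: summation.} Each variable $c_a'$ ranges over an interval of length $4\varepsilon_m$ if $a\in B\setminus\{a_*\}$, and of length $2\varepsilon_m$ otherwise. Each of $t_1,\ldots,t_l$ has a density bounded by $\varepsilon_m^{-1}$, because the sequence $(\varepsilon_m)$ is decreasing. By Fubini's theorem and \eqref{eq:eps}, the conditional probability that a bad pair exists is at most
\[
    2^n\,\varepsilon_m^{-l-1}\Lambda^\kappa\beta\le\lambda^{c\rho-b}.
\]
This bound does not depend on the coefficients on which we conditioned. We sum over the cells, remove the conditioning, and sum over the types with the given $j$. The result is at most $\lambda_j^{c_1\rho-b}$, where $c_1$ depends only on $d$. Choose $c_0\ge c_1+1$. Then the probability in Proposition \ref{p:prob} is at most
\[
    \sum_{j<J}\lambda_j^{-1}\le2\lambda_0^{-1}\le e^{-n}.
\]
This completes the proof of Proposition \ref{p:prob}, and with it the proofs of Theorems \ref{t:main} and \ref{t:smooth}. \qed

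\end{document}
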